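\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lks}{\lambda_{\mathrm{KS}}}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Pr}{\mathbf{Pr}}

\title{The Exact Threshold for Spectral Independence\\ and Optimal Mixing of the Hardcore Model on Trees}
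\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fugacities for which the hardcore model is spectrally independent on all trees. The threshold is
\[
\lambda^\star=\frac{500+225\sqrt5}{64}\approx 15.674,
\]
the Kesten--Stigum bound of the $5$-ary tree. Chen, Yang, Yin, and Zhang (2024) had placed it between $\e^2$ and $28.15$.
\begin{itemize}
\item For $\lambda<\lambda^\star$, every $n$-vertex tree has constant spectral independence, and its Glauber dynamics has spectral gap $\Omega(n^{-1})$ and mixing time $O(n\log n)$. No constant depends on the maximum degree. Earlier $O(n\log n)$ bounds at constant fugacity required bounded degree.
\item For $\lambda\ge\lambda^\star$, all three properties fail. The worst-case spectral independence is $\Theta(\log^2n)$ at $\lambda^\star$ and polynomial in $n$ above it.
\end{itemize}
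We also find the threshold for each maximum degree. As a consequence, the Kesten--Stigum bound is the exact reconstruction threshold of the hardcore model on the $d$-ary tree for $d=2,3,4,5$.
\end{abstract}

\section{Introduction}

The Glauber dynamics is the basic Markov chain for sampling from a Gibbs distribution, and much of what is known about its speed now comes from \emph{spectral independence}~\cite{ALO20}. Let $\mu$ be a distribution over $2^{V}$ whose marginals lie in $(0,1)$. Its influence matrix is
\[
\forall u,v\in V,\quad \Psi_\mu(u,v):=\Pr_\mu[v\mid u]-\Pr_\mu[v\mid\overline u],
\]
and $\mu$ is \emph{$\eta$-spectrally independent} if $\lambda_{\max}(\Psi_\mu)\le\eta$.

The \emph{hardcore model} on a graph with fugacity $\lambda>0$ gives each independent set $I$ probability $\mu(I)\propto\lambda^{|I|}$. On general graphs of maximum degree $\Delta$, efficient sampling ends at the uniqueness threshold, which is of order $1/\Delta$~\cite{Wei06,Sly10}. Trees behave differently. Efthymiou, Hayes, \v{S}tefankovi\v{c}, and Vigoda~\cite{EHSV23} proved constant spectral independence on all trees for $\lambda<1.3$, although the total influence is unbounded there. Chen, Yang, Yin, and Zhang~\cite{CYYZ24} extended the range to $\lambda<\e^2\approx7.39$. In that range they obtained spectral gap $\Omega(n^{-1})$ on all trees, and mixing time $O(n\log n)$ on trees of bounded degree. They also showed that spectral independence is unbounded for $\lambda>28.15$. To our knowledge, neither bound has been improved, and the problem they raised has stayed open:

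\vspace{1ex}
{\centering\it At which fugacity does optimal mixing on arbitrary trees end?\par}
\vspace{1ex}

In this paper, we give the exact answer. For an integer $d\ge2$, let $x=x_d(\lambda)\in(0,1)$ be the solution of $x=\lambda(1-x)^{d+1}$. It is increasing in $\lambda$, and the \emph{Kesten--Stigum bound} is the fugacity at which $dx^2=1$:
\[
\lks(d):=\frac{d^{d/2}}{(\sqrt d-1)^{d+1}}.
\]
For $3\le\Delta\le\infty$, put $\lambda^\star(\Delta):=\lks(\min\{\Delta-1,5\})$. The values are
\[
\begin{array}{c|cccc}
\Delta&3&4&5&6\le\Delta\le\infty\\ \hline
\lambda^\star(\Delta)&28.142\ldots&18.093\ldots&16&\lambda^\star=15.673\ldots
\end{array}
\]

\paragraph{Below the threshold.}
Our main theorem covers the whole subcritical range. The case $\Delta=\infty$ places no restriction on the tree.

\begin{theorem}\label{thm:main}
Let $3\le\Delta\le\infty$ and $\delta\in(0,1)$. Let $T$ be a tree with $n\ge2$ vertices and maximum degree at most $\Delta$, and let $0<\lambda\le(1-\delta)\lambda^\star(\Delta)$. The Gibbs distribution $\mu$ of the hardcore model on $T$ with fugacity $\lambda$ satisfies
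\[
\lambda_{\max}(\Psi_\mu)=O(\delta^{-2}).
\]
Moreover, the Glauber dynamics on $\mu$ has spectral gap at least $\e^{-O(1/\delta)}\,n^{-1}$ and mixing time at most $\e^{O(1/\delta)}\,n\log n$. All implied constants are absolute.
\end{theorem}

The spectral independence bound is proved in Section~\ref{sec:SI}. As in~\cite{CYYZ24}, we work with the inverse of the influence matrix. That paper bounds an unweighted sum of squared correlations around each vertex. We weight the sum by a potential function, chosen so that nothing is lost on the extremal tree. For trees of arbitrary degree, the potential is a superadditive function of the kind used for cutting planes in integer programming. It lets us use the fact that the number of children is an integer.

The bounds on the dynamics are proved in Section~\ref{sec:mixing}. Here the obstacle is that marginals can be exponentially small in the degree. We avoid it by factorizing entropy over \emph{stars} instead of single sites, and then returning to the single-site chain by censoring.

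\paragraph{At and above the threshold.}
Let $\eta_n(\Delta,\lambda)$ be the largest value of $\lambda_{\max}(\Psi_\mu)$ for the hardcore model with fugacity $\lambda$ on a tree with at most $n$ vertices and maximum degree at most $\Delta$.

\begin{theorem}\label{thm:sharp}
Let $3\le\Delta\le\infty$, $d=\min\{\Delta-1,5\}$, and $n\ge2$.
\begin{enumerate}
\item If $\lambda=(1-\delta)\lambda^\star(\Delta)$ with $\delta\in[0,1)$, then $\eta_n(\Delta,\lambda)=\Theta(\min\{\delta^{-2},\log^2n\})$, with absolute implied constants.
\item If $\lambda>\lambda^\star(\Delta)$, then $\eta_n(\Delta,\lambda)=\Omega_\lambda(n^{c})$, where $c=\log_d\bigl(d\,x_d(\lambda)^2\bigr)>0$.
\end{enumerate}
In particular, for every $\lambda\ge\lambda^\star(\Delta)$ there are arbitrarily large trees of maximum degree at most $\Delta$ on which the Glauber dynamics has spectral gap $O_\lambda(1/(n\log^2n))$ and mixing time $\Omega_\lambda(n\log^2n)$, where $n$ is the number of vertices.
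\end{theorem}

Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:SI}. Thus constant spectral independence, spectral gap $\Omega(n^{-1})$, and mixing time $O(n\log n)$ each hold on all trees \emph{if and only if} $\lambda<\lambda^\star$. We do not know whether the factor $\e^{O(1/\delta)}$ in Theorem~\ref{thm:main} can be made polynomial in $1/\delta$, and we do not determine the mixing time at $\lambda^\star$.

\paragraph{Reconstruction.}
In the hardcore \emph{broadcast process} on the $d$-ary tree, the root is occupied with probability $x_d(\lambda)$. A child of an unoccupied vertex is occupied with the same probability, independently, and a child of an occupied vertex is unoccupied. \emph{Non-reconstruction} means that the spins at depth $\ell$ become independent of the root spin as $\ell\to\infty$. Let $\lambda_r(d)$ be the supremum of the fugacities at which this holds. The channel has second eigenvalue $-x_d(\lambda)$, so reconstruction is possible for all $\lambda>\lks(d)$ by the Kesten--Stigum theorem~\cite{KS66}.

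\begin{corollary}\label{cor:recon}
For every $d\ge2$, non-reconstruction holds whenever $\lambda<\lks(\min\{d,5\})$. Hence $\lambda_r(d)=\lks(d)$ for $d\in\{2,3,4,5\}$, and $\min_{d\ge2}\lambda_r(d)=\lambda^\star$.
\end{corollary}

Corollary~\ref{cor:recon} is proved in Section~\ref{sec:recon}. It confirms the expectation, stated in~\cite{EHSV23,CYYZ24}, that optimal mixing on arbitrary trees ends at the reconstruction threshold.

\subsection{Related work}

\paragraph{Spectral independence beyond total influence.}
The paper~\cite{CYYZ24} also treats the monomer-dimer model on graphs of large girth. Chen, Chen, and Zhang~\cite{CCZ26} have since proved degree-free spectral independence for that model on all simple graphs, and Miao and Yin~\cite{MY26} proved near-linear mixing. The general criterion of~\cite{MY26} loses the logarithm of the smallest marginal, which for the hardcore model can be of order $\Delta$.

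\paragraph{Glauber dynamics on trees.}
Berger, Kenyon, Mossel, and Peres~\cite{BKMP05} showed that an optimal spectral gap implies non-reconstruction. Martinelli, Sinclair, and Weitz~\cite{MSW04} developed the level-by-level analysis of entropy, a form of which we use at small fugacity. Restrepo, \v{S}tefankovi\v{c}, Vera, Vigoda, and Yang~\cite{RSVVY14} constructed boundary conditions that slow down the hardcore dynamics by approximating the fixed point of the tree recursion. Our lower bound follows their idea.

\paragraph{Entropy methods.}
We use entropic independence~\cite{AJKPV22}, the field dynamics~\cite{CFYZ21} in the localization form of Chen and Eldan~\cite{CE22}, and the censoring inequality of Peres and Winkler~\cite{PW13}. Feng and Yang~\cite{FY26} earlier combined entropic independence with monotonicity to compare the field dynamics with the Glauber dynamics.

\paragraph{Reconstruction for the hardcore model.}
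Martin~\cite{Mar03} proved non-reconstruction for $\lambda\le\e-1$ at every degree. For large $d$ the Kesten--Stigum bound is not tight, and the asymptotics of the threshold are known~\cite{BW04,BST10}. The bound is tight for binary channels that are close enough to symmetric~\cite{BCMR06}. For the hardcore model at small degree, the cavity method predicts a continuous transition~\cite{BKZZ13}, in agreement with Corollary~\ref{cor:recon}.

\section{Preliminaries}

\subsection{Notations and conventions}

Logarithms are natural unless a base is shown. We work with a rooted forest on a vertex set $V$ of size $n$. The parent of $v$ is $p_v$, its set of children is $C(v)$, and $L_k$ is the set of vertices at depth $k\ge0$. We allow a fugacity $\lambda_v\ge0$ at each vertex, so that $\mu(I)\propto\prod_{v\in I}\lambda_v$. The indicator that $v$ is occupied is $X_v$, and its mean under a distribution $\nu$ is $\nu_v$. For a root $v$ we set $X_{p_v}=0$.

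Let $a_v:=\Pr_\mu[X_v=1\mid X_{p_v}=0]$. Given the spins outside the subtree of $v$, the vertex $v$ is occupied with probability $a_v(1-X_{p_v})$. We have the standard recursions
\begin{equation}\label{eq:recursion}
\frac{a_u}{1-a_u}=\lambda_u\prod_{v\in C(u)}(1-a_v),\qquad \mu_u=(1-\mu_{p_u})\,a_u .
\end{equation}
All upper bounds are proved under the following condition.

\begin{condition}[$\delta$-subcriticality]\label{cond:sub}
Let $\delta\in[0,1)$. There is $d\in\{2,3,4,5\}$ such that $\lambda_v\le(1-\delta)\lks(d)$ for all $v$, and such that, if $d\le4$, every vertex has at most $d$ children.
\end{condition}

A tree as in Theorem~\ref{thm:main} satisfies the condition once it is rooted at a leaf. The condition survives deleting vertices and lowering fugacities. It implies $\lambda_v<29$, and therefore $a_v\le29/30$ and $\mu_v\ge a_v/30$. Vertices of fugacity zero are never occupied. We delete them whenever we divide by $a_v$ or $\mu_v$.

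\subsection{Markov chains and mixing time}

To \emph{update} a vertex is to resample its spin from $\mu$ conditioned on all other spins. The Glauber dynamics $P$ updates a uniformly random vertex in each step. Write $d_{\mathrm{TV}}(N)$ for the largest total variation distance between $P^N(I,\cdot)$ and $\mu$ over initial states $I$. The mixing time is the least $N$ with $d_{\mathrm{TV}}(N)<1/4$, and the spectral gap is $1-\lambda_2(P)$. We use the standard facts~\cite[Chapter 12]{LP17} that $|\lambda_2(P)|^N\le2d_{\mathrm{TV}}(N)$, and that the mixing time is at least $(\mathrm{gap}^{-1}-1)\log2$.

Order the independent sets by $I\preceq I'$ if $X_v(I)\le X_v(I')$ at even depths and $X_v(I)\ge X_v(I')$ at odd depths. For positive fugacities, the set $I^+$ of all vertices of even depth is the top state, and its complement $I^-$ is the bottom state. Updates can be coupled so as to preserve $\preceq$, so the system is monotone.

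\begin{proposition}[censoring inequality {\cite[Theorem 1.1]{PW13}}]\label{prop:censor}
Start a monotone system at its top state. The law obtained by updating a fixed sequence of vertices is stochastically dominated by the law obtained by updating any fixed subsequence. From the bottom state, the domination is reversed.
\end{proposition}

\subsection{Spectral independence and related matrices}

Let $\Pi:=\diag\{\mu_v(1-\mu_v)\}$. Then $\Psi_\mu=\Pi^{-1}\Cov_\mu(X)$, so
\begin{equation}\label{eq:sym}
\lambda_{\max}(\Psi_\mu)=\lambda_{\max}\bigl(\Pi^{-1/2}\Cov_\mu(X)\,\Pi^{-1/2}\bigr).
\end{equation}
A linear function $f^\top X$ has variance $f^\top\Cov_\mu(X)f$, and its Dirichlet form under $P$ is at most $f^\top\Pi f/n$. This gives the known bound
\begin{equation}\label{eq:gap-upper}
\mathrm{gap}\le\frac1{n\,\lambda_{\max}(\Psi_\mu)}.
\end{equation}

\subsection{Entropy toolkit}

We write $\KL\nu\mu$ for relative entropy, always with $\nu$ absolutely continuous with respect to $\mu$. For disjoint $S,S'\subseteq V$, let $D_\nu(S\mid S')$ be the relative entropy between the conditional laws of $X_S$ given $X_{S'}$ under $\nu$ and $\mu$, averaged over $X_{S'}\sim\nu$. Put $D_\nu(S)=D_\nu(S\mid\varnothing)$. We use the chain rule freely. By convexity,
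\begin{equation}\label{eq:more-cond}
D_\nu(S\mid S')\le D_\nu(S\mid S'\cup S'')
\end{equation}
whenever $X_S$ and $X_{S''}$ are independent under $\mu$ given $X_{S'}$.

For the density $f=\nu/\mu$ and a random variable $Y$, write $f_Y=\E_\mu[f\mid Y]$ and
\[
\Ent(f\mid Y):=\E_\mu[f\log f]-\E_\mu[f_Y\log f_Y].
\]
Then $\Ent(f\mid X_{V\setminus U})=D_\nu(U\mid V\setminus U)$. Jensen's inequality gives $\Ent(f\mid Y,Y')\le\Ent(f\mid Y)$.

\begin{proposition}[tensorization]\label{prop:tensor}
Let $\mu=\bigotimes_j\mu^{j}$, let $K=\bigotimes_jK^j$ and $Q=\bigotimes_jQ^j$ be products of Markov kernels, and let $\alpha,\beta\ge0$. If
\[
\alpha\,\KL{\nu K^j}{\mu^jK^j}+\beta\,\KL{\nu Q^j}{\mu^jQ^j}\le\KL\nu{\mu^j}
\]
for all $j$ and all $\nu$, then $\alpha\,\KL{\nu K}{\mu K}+\beta\,\KL{\nu Q}{\mu Q}\le\KL\nu\mu$ for all $\nu$.
\end{proposition}

\begin{proof}
Let $\nu^j$ be the conditional law under $\nu$ of the $j$th input given the earlier inputs. The chain rule and convexity give $\KL{\nu K}{\mu K}\le\sum_j\E_\nu\KL{\nu^jK^j}{\mu^jK^j}$, and likewise for $Q$. Finally, $\sum_j\E_\nu\KL{\nu^j}{\mu^j}=\KL\nu\mu$.
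\end{proof}

Let $\Phi(x,y):=x\log(x/y)-x+y\ge0$, with $\Phi(0,0)=0$. This function is homogeneous of degree one, and $\KL\nu\mu=\sum_I\Phi(\nu(I),\mu(I))$.

\begin{proposition}\label{prop:Phi}
For $x\ge0$ and $y,z>0$,
\begin{equation}\label{eq:triangle}
\Phi(x,z)\le2\Phi(x,y)+(y-z)^2/z.
\end{equation}
If $x\le1$ and $y\le a\le1$, then
\begin{equation}\label{eq:subgauss}
(x-y)^2\log(29/a)\le11\,\Phi(x,y).
\end{equation}
Both inequalities also hold when $x=y=0$ and $a>0$.
\end{proposition}

\begin{proof}
With $s=\log(y/z)$ we have $\Phi(x,z)=\Phi(x,y)+\Phi(y,z)+(x-y)s$. Since $\Phi(x,y\e^s)\ge0$,
\[
(x-y)s\le\Phi(x,y)+y(\e^s-1-s)=\Phi(x,y)+(y-z)^2/z-\Phi(y,z).
\]
This proves \eqref{eq:triangle}.

Taylor's theorem gives $(x-y)^2\le2\max\{x,y\}\,\Phi(x,y)$. If $x\le\sqrt a$, then \eqref{eq:subgauss} follows from $2\sqrt a\log(29/a)\le2\log29$. If $x>\sqrt a$, then $x/y\ge a^{-1/2}$. The inequality $\frac{x+y}2\log(x/y)\ge x-y$ then gives
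\[
\Phi(x,y)\ge\tfrac12(x-y)\log(x/y)\ge\tfrac14(x-y)^2\log(1/a).
\]
Combine this with $(x-y)^2\le2\Phi(x,y)$ and $4+2\log29<11$. The case $x=y=0$ is immediate.
\end{proof}

\section{Method of triangular inverse}\label{sec:method}

On a tree, the inverse of the covariance matrix is sparse, and its quadratic form is a sum of squares indexed by the vertices~\cite{CYYZ24}. We use this fact in triangular form. In this form the matrix involves only the numbers $a_v$, each of which depends only on the subtree of $v$.

\begin{definition}\label{def:A}
Let $A\in\mathbb R^{V\times V}$ have entries $A(v,p_v)=a_v$ for non-roots $v$, and zeros elsewhere. Equip $\mathbb R^V$ with the norm $\norm z^2:=\sum_vz_v^2/a_v$. Define $\Gamma:=\norm{(\Id+A)^{-1}}$, using the corresponding operator norm.
\end{definition}

\begin{proposition}\label{prop:Gamma}
If all fugacities lie in $(0,\Lambda]$, then
\[
(1+\Lambda)^{-2}\,\Gamma^2\le\lambda_{\max}(\Psi_\mu)\le(1+\Lambda)^2\,\Gamma^2 .
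\]
\end{proposition}

\begin{proof}
Let $\xi_v:=X_v-a_v(1-X_{p_v})$. By \eqref{eq:recursion}, $\xi=(\Id+A)(X-\E X)$. The variable $\xi_v$ has mean zero given the spins outside the subtree of $v$. Hence the $\xi_v$ are uncorrelated, with covariance matrix $\Xi=\diag\{\mu_v(1-a_v)\}$. Put $R=\diag\{a_v\}$. By \eqref{eq:sym} and Definition~\ref{def:A},
\[
\lambda_{\max}(\Psi_\mu)=\norm{\Pi^{-1/2}(\Id+A)^{-1}\Xi^{1/2}}_2^2,\qquad
\Gamma^2=\norm{R^{-1/2}(\Id+A)^{-1}R^{1/2}}_2^2 .
\]
Both $\Pi$ and $\Xi$ lie between $(1+\Lambda)^{-2}R$ and $R$, which proves the claim.
\end{proof}

To bound $\Gamma$, we look for an equivalent norm in which $A$ is a contraction.

\begin{condition}[contracting weights]\label{cond:weights}
There are weights $(W_v)_{v\in V}$ and parameters $M\ge1$ and $\varepsilon\in[0,1)$ such that, for every $u\in V$,
\[
\frac1{2a_u}\le W_u\le\frac M{a_u}\qquad\text{and}\qquad\sum_{v\in C(u)}a_v^2W_v\le(1-\varepsilon)W_u .
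\]
\end{condition}

\begin{lemma}\label{lem:Gamma}
If Condition~\ref{cond:weights} holds and $a_v\le29/30$ for all $v$, then
\[
\Gamma=O\bigl(\sqrt M\,\min\{\varepsilon^{-1},\log(2n)\}\bigr).
\]
\end{lemma}

\begin{proof}
For every $z$,
\[
\sum_vW_v(Az)_v^2=\sum_uz_u^2\sum_{v\in C(u)}a_v^2W_v\le(1-\varepsilon)\sum_uW_uz_u^2 .
\]
Hence $\norm{A^k}\le\sqrt{2M}\,(1-\varepsilon)^{k/2}$. For $k\ge1$ we also have
\[
\norm{A^k}^2=\max_{u}\sum_{u,u_1,\dots,u_k}a_u\,a_{u_1}^2\cdots a_{u_{k-1}}^2\,a_{u_k}\le n\,(29/30)^{2k},
\]
where the sum is over downward paths starting at $u$. Since $A$ is nilpotent, $\Gamma\le\sum_{k\ge0}\norm{A^k}$. The first bound gives $\Gamma=O(\sqrt M/\varepsilon)$. Using the first bound for $k\le30\log(2n)$ and the second for larger $k$ gives $\Gamma=O(\sqrt M\log(2n))$.
\end{proof}

\section{Spectral independence in the hardcore model}\label{sec:SI}

In this section, we prove the spectral independence bound of Theorem~\ref{thm:main} and all of Theorem~\ref{thm:sharp}. The key statement is the following.

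\begin{lemma}\label{lem:weights}
There are absolute constants $M\ge1$ and $c>0$ such that Condition~\ref{cond:sub} implies Condition~\ref{cond:weights} with parameters $M$ and $\varepsilon=c\delta$.
\end{lemma}

Together with Lemma~\ref{lem:Gamma}, this shows that every $\delta$-subcritical model satisfies
\begin{equation}\label{eq:Gamma-bound}
\Gamma=O\bigl(\min\{\delta^{-1},\log(2n)\}\bigr).
\end{equation}
By Proposition~\ref{prop:Gamma}, the upper bounds on $\lambda_{\max}(\Psi_\mu)$ in Theorems~\ref{thm:main} and~\ref{thm:sharp} follow.

\subsection{Analysis of local influences (proof of Lemma~\ref{lem:weights})}

For $a\in(0,1)$, define
\[
t(a):=-\log(1-a),\qquad B_d(a):=\log\lks(d)-\log\frac a{1-a}.
\]
Under Condition~\ref{cond:sub}, the recursion \eqref{eq:recursion} becomes a budget constraint on the children of $u$:
\begin{equation}\label{eq:budget}
\delta+\sum_{v\in C(u)}t(a_v)\le B_d(a_u)\le\log(29/a_u).
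\end{equation}
We obtain the weights from a potential function adapted to this constraint.

\begin{lemma}[potential]\label{lem:potential}
For each $d\in\{2,3,4,5\}$ there are a constant $M_0\ge1$ and a function $g$ on $[0,\infty)$, with $s/2\le g(s)\le M_0s$, for which the following holds. Let $a\in(0,1)$ and $\delta,s_1,\dots,s_m\ge0$ satisfy $\delta+\sum_is_i\le B_d(a)$, where $m\le d$ if $d\le4$. Then
\[
\frac\delta2+\sum_{i=1}^mg(s_i)\le\frac{g(t(a))}{a^2}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Set $W_u:=g(t(a_u))/a_u^2$. Since $a\le t(a)\le30a$ for $a\le29/30$, we have $1/(2a_u)\le W_u\le M/a_u$ with $M=30M_0$. By \eqref{eq:budget} and Lemma~\ref{lem:potential},
\[
\sum_{v\in C(u)}a_v^2W_v=\sum_{v\in C(u)}g(t(a_v))\le\min\Bigl\{W_u-\frac\delta2,\ M_0\log\frac{29}{a_u}\Bigr\}.
\]
Fix $a_0\in(0,1)$ such that $M_0\log(29/a)\le1/(4a)$ for all $a\le a_0$. If $a_u\le a_0$, the sum is at most $W_u/2$. Otherwise $W_u\le M/a_0$, and the sum is at most $(1-\delta a_0/(2M))W_u$. So $c=a_0/(2M)$ works. There are only four values of $d$, so the constants may be taken absolute.
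\end{proof}

We build $g$ from affine functions, each of which is tight on a critical regular tree. Define
\[
J(a):=\frac{a(1+a)}{1-a}-2t(a),\qquad\kappa_d:=\tfrac12J\bigl(1/\sqrt d\bigr).
\]
We will use the values
\begin{align*}
\kappa_4&=\tfrac34-\log2=0.0568\ldots\in(0.05,0.06),\\
\kappa_5&=\tfrac{5+3\sqrt5}{20}+\log\bigl(1-\tfrac1{\sqrt5}\bigr)=-0.0073\ldots\in(-0.01,0).
\end{align*}
We have $J(0)=0$ and $J'(a)=(4a-1-a^2)/(1-a)^2$. Thus $J$ decreases on $(0,2-\sqrt3)$ and increases on $(2-\sqrt3,1)$. Since $1/\sqrt5>2-\sqrt3$, it follows that $\kappa_2>\kappa_3>\kappa_4>0$.

\begin{lemma}\label{lem:tangent}
The inequality
\[
a^2\bigl(B_d(a)+d\kappa_d\bigr)\le t(a)+\kappa_d
\]
holds for all $a\in(0,1)$ if $d\in\{2,3,4\}$, and for all $a\in[1/20,1)$ if $d=5$.
\end{lemma}

\begin{proof}
Let $x=1/\sqrt d$ and $H(a):=(t(a)+\kappa_d)/a^2-d\kappa_d-B_d(a)$. Since $\lks(d)=x/(1-x)^{d+1}$, we have $B_d(x)=d\,t(x)$, and so $H(x)=0$. Differentiating gives
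\[
a^3H'(a)=J(a)-J(x).
\]
If $d\le4$, then $J(x)>0$. Hence $H'$ is negative on $(0,x)$ and positive on $(x,1)$, and $H\ge0$.

If $d=5$, then $J(x)<0$. The signs of $H'$ are $+,-,+$ in this order, with the last change at $x$. The minimum of $H$ on $[1/20,1)$ is therefore attained at $1/20$ or at $x$. Finally, $H(1/20)\ge400\,(0.05-0.01)-\log(16\cdot19)>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:potential} for $d\le4$]
Let $M_0=\log29+d\kappa_d$ and $g(s)=\min\{s+\kappa_d,\,M_0s\}$. Since $m\le d$ and $\kappa_d>0$,
\[
\delta+\sum_ig(s_i)\le B_d(a)+d\kappa_d .
\]
The quantity $a^2(B_d(a)+d\kappa_d)$ is at most $t(a)+\kappa_d$ by Lemma~\ref{lem:tangent}. It is also at most $M_0a\le M_0t(a)$, because $a\log(29/a)\le\log29$. So it is at most $g(t(a))$.
\end{proof}

For $d=5$ the number of children is unrestricted. The affine function $s+\kappa_5$ is suited to five or more children, since $\kappa_5<0$. The function $s+\kappa_4$ is suited to four or fewer, since $\kappa_4>0$. We join the two by a rounding function of the type used in Gomory's mixed-integer cuts (see~\cite{NW88}).

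\begin{proof}[Proof of Lemma~\ref{lem:potential} for $d=5$]
Write $\sigma=-\kappa_5$, $\kappa=\kappa_4$, $t=t(a)$, and $B=B_5(a)$. We may assume $B\ge0$, that is, $a\le a_{\max}:=\lambda^\star/(1+\lambda^\star)$.

We first choose the relative scale of the two affine functions. On $(0,a_{\max}]$ consider
\[
\varphi(a):=\frac{t-\sigma}{t+\kappa},\qquad\chi(a):=\frac{B-5\sigma}{B+4\kappa}.
\]
The function $\varphi$ is increasing and less than $1$, and $\chi$ is decreasing. At $a=1/10$ we have $0.1<t<0.11$ and $B>4$, so $1/2<\varphi<3/4<\chi$. At $a_{\max}$ we have $\chi<0<\varphi$. Hence there is $\bar a\in(1/10,a_{\max})$ with
\[
\theta:=\varphi(\bar a)=\chi(\bar a)\in(1/2,1).
\]
By monotonicity,
\begin{align}
t-\sigma\le\theta(t+\kappa)\quad\text{and}\quad B-5\sigma\ge\theta(B+4\kappa)&\qquad\text{for }a\le\bar a,\label{eq:left}\\
t-\sigma\ge\theta(t+\kappa)\quad\text{and}\quad B-5\sigma\le\theta(B+4\kappa)&\qquad\text{for }a\ge\bar a.\label{eq:right}
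\end{align}

Now define
\[
g(s):=\max_{k\in\mathbb Z_{\ge0}}\ \min\{\,s-k\sigma,\ \theta(s+k\kappa)\,\}.
\]
Then $\theta s\le g(s)\le s$, the lower bound coming from $k=0$. Adding the maximizers for $s$ and $s'$ shows that $g(s)+g(s')\le g(s+s')$. In particular $g$ is nondecreasing, and
\[
\frac\delta2+\sum_ig(s_i)\le g(\delta)+\sum_ig(s_i)\le g(B).
\]
It remains to prove $a^2g(B)\le g(t)$. Taking $k=1$ gives the first of the next two bounds. Separating $k\ge5$ from $k\le4$ gives the second:
\begin{equation}\label{eq:g-bounds}
g(t)\ge\min\{t-\sigma,\ \theta(t+\kappa)\},\qquad g(B)\le\max\{B-5\sigma,\ \theta(B+4\kappa)\}.
\end{equation}

\textit{Case 1: $a\le1/20$.} Here $a^2g(B)\le a^2\log(16/a)\le a\cdot\frac{\log320}{20}\le\frac a2\le g(t)$.

\textit{Case 2: $1/20\le a\le\bar a$.} By \eqref{eq:left}, \eqref{eq:g-bounds}, and Lemma~\ref{lem:tangent} with $d=5$,
\[
a^2g(B)\le a^2(B-5\sigma)\le t-\sigma\le g(t).
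\]

\textit{Case 3: $a\ge\bar a$.} Since $\lks(5)<\lks(4)$, we have $B\le B_4(a)$. By \eqref{eq:right}, \eqref{eq:g-bounds}, and Lemma~\ref{lem:tangent} with $d=4$,
\[
a^2g(B)\le\theta a^2\bigl(B_4(a)+4\kappa\bigr)\le\theta(t+\kappa)\le g(t).\qedhere
\]
\end{proof}

\subsection{Lower bounds on spectral independence}

We construct trees with uniform fugacity on which $a_v$ is close to $x_d(\lambda)$, following the idea of~\cite{RSVVY14}. For a vertex $v$, let $\pi_v$ be the product of $a_u$ over the non-root vertices $u$ on the path from the root to $v$, including $v$.

\begin{lemma}\label{lem:construct}
Let $d\ge2$, $\lambda>0$, and $x=x_d(\lambda)$. There is an integer $k_0$, bounded when $\lambda$ ranges over a compact subset of $(0,\infty)$, with the following property. For every $m\ge0$ there is a rooted tree with at most $d^{m+k_0+1}$ vertices, each having at most $d$ children, such that for all $j\le m$ and $v\in L_j$,
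\[
|L_j|=d^j,\qquad x/2\le a_v\le2x,\qquad x^j/2\le\pi_v\le2x^j .
\]
\end{lemma}

\begin{proof}
Define the \emph{value} of a rooted tree to be $t(a_r)$, where $r$ is its root. The empty tree has value $0$. By \eqref{eq:recursion}, if the subtrees of the root have total value $s$, then the tree has value $\psi(s):=\log(1+\lambda\e^{-s})$. On $[0,\infty)$ the function $\psi$ is decreasing and $\rho$-Lipschitz, with $\rho=\lambda/(1+\lambda)$. Also $\tau:=t(x)$ satisfies $\tau=\psi(d\tau)$.

We build trees $T_k^-$ and $T_k^+$ with values $\tau_k^-\le\tau\le\tau_k^+$. Let $T_0^-$ be empty and let $T_0^+$ be a single vertex. Given $T_k^\pm$, choose $i\in\{0,\dots,d-1\}$ with
\[
i\tau_k^++(d-i)\tau_k^-\le d\tau\le(i+1)\tau_k^++(d-i-1)\tau_k^- .
\]
Form $T_{k+1}^+$ by attaching $i$ copies of $T_k^+$ and $d-i$ copies of $T_k^-$ to a new root. Form $T_{k+1}^-$ in the same way with $i+1$ and $d-i-1$ copies. Then $\tau_{k+1}^-\le\tau\le\tau_{k+1}^+$. The two total values differ by $\tau_k^+-\tau_k^-$, so by induction $\tau_k^+-\tau_k^-\le\rho^k\log(1+\lambda)$.

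Choose $k_0\ge1$ with $\rho^{k_0}\log(1+\lambda)\le x(1-\rho)/2$, and take the tree $T_k^+$ with $k=m+k_0$. It has at most $d^{k+1}$ vertices, and its levels $0,\dots,m$ are complete. A vertex $v\in L_j$ is the root of a copy of $T_{k-j}^\pm$, so
\[
|a_v-x|\le|t(a_v)-\tau|\le\rho^{k-j}\log(1+\lambda).
\]
Along any path through levels $0,\dots,m$, the errors $|a_v/x-1|$ therefore sum to at most $1/2$. This gives the bounds on $a_v$ and $\pi_v$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:sharp}]
By Proposition~\ref{prop:Gamma}, it suffices to bound $\Gamma$ from below on the tree of Lemma~\ref{lem:construct}. Its maximum degree is at most $d+1\le\Delta$. Put $\beta=dx^2$. For $j\le m$, the sum $\sum_{v\in L_j}\pi_v^2/a_v$ lies within a factor $8$ of $\beta^j/x$. A single vertex has $\lambda_{\max}(\Psi_\mu)=1$, so we may assume that $n$ is large and, in the first part, that $\delta\le1/2$.

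In the first part, $x\le d^{-1/2}$. Hence $x=\lambda(1-x)^{d+1}\ge(1-\delta)d^{-1/2}$, and $(1-\delta)^2\le\beta\le1$. Let $m$ be the integer part of $\min\{1/\delta,\ \log_dn-k_0-1\}$. Then $1/16\le\beta^j\le1$ for all $j\le m$. Set $y_v=(-1)^j\pi_v$ for $v\in L_j$ with $j\le m$, and $y_v=0$ on deeper levels. The vector $z=(\Id+A)^{-1}y$ satisfies $z_v=y_v-a_vz_{p_v}$. By induction, $z_v=(j+1)y_v$ for $v\in L_j$ with $j\le m$. Therefore
\[
\Gamma^2\ge\frac{\norm z^2}{\norm y^2}\ge\frac1{64}\cdot\frac{\sum_{j\le m}(j+1)^2\beta^j}{\sum_{j\le m}\beta^j}=\Omega(m^2).
\]
Here $\lambda\in[7,29]$ and $d\le5$, so $k_0=O(1)$. This proves the first part.

In the second part, $\beta>1$. Take $m=\lfloor\log_dn\rfloor-k_0-1$, and let $y$ be the indicator of the root. Then $|z_v|=\pi_v$, and so $\Gamma^2\ge\beta^m/16=\Omega_\lambda(n^c)$.

The statements about the spectral gap and the mixing time follow from \eqref{eq:gap-upper}.
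\end{proof}

\section{Fast mixing of Glauber dynamics}\label{sec:mixing}

In this section, we prove the remaining part of Theorem~\ref{thm:main}, and then Corollary~\ref{cor:recon}. For $i\in\{0,1,2\}$, let
\[
U_i:=\bigcup_{k\ge0,\ k\equiv i\ (\mathrm{mod}\ 3)}(L_k\cup L_{k+1}).
\]
The set $U_i$ induces a disjoint union of stars. Their \emph{centers} lie on the levels $k\equiv i$, and their \emph{leaves} are the children of the centers. Put $q:=1-\e^{-1}$. Let $K_i$ be the Markov kernel that first updates each center independently with probability $q$, and then updates each leaf independently with probability $q$.

The proof rests on two lemmas.

\begin{lemma}[contraction on stars]\label{lem:star}
If all fugacities are at most $29$, then for every $\nu$ and $i$,
\[
\KL{\nu K_i}\mu\le\KL\nu\mu-\tfrac1{100}\,D_\nu(U_i\mid V\setminus U_i).
\]
\end{lemma}

\begin{lemma}[factorization over stars]\label{lem:factor}
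Under Condition~\ref{cond:sub} with $\delta>0$, every $\nu$ satisfies
\[
\KL\nu\mu\le\e^{O(1/\delta)}\sum_{i=0}^2D_\nu(U_i\mid V\setminus U_i).
\]
\end{lemma}

\begin{proof}[Proof of the spectral gap and mixing time bounds in Theorem~\ref{thm:main}]
If $\lambda<1/(2n)$, path coupling in the Hamming metric contracts by a factor $1-1/n+\lambda\le1-1/(2n)$. Then $d_{\mathrm{TV}}(N)\le n(1-1/(2n))^N$, and both bounds follow. So assume $\lambda\ge1/(2n)$. Every independent set then has probability at least $(\min\{\lambda,1\}/(1+\lambda))^n\ge(30n)^{-n}$.

By the two lemmas, there is $\gamma=\e^{-O(1/\delta)}\in(0,1)$ such that every $\nu$ admits an index $i$ with $\KL{\nu K_i}\mu\le(1-\gamma)\KL\nu\mu$. Fix $N$ and put $R=\lfloor N/(4n)\rfloor$. Choosing indices one at a time, we obtain a deterministic sequence $i_1,\dots,i_R$ for which the law $\nu^+$ produced from $I^+$ by $K_{i_1}\cdots K_{i_R}$ satisfies
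\[
\KL{\nu^+}\mu\le(1-\gamma)^R\,n\log(30n).
\]
By Pinsker's inequality, $\nu^+$ is within total variation distance $\zeta:=\sqrt{(1-\gamma)^R\,n\log(30n)}$ of $\mu$.

Place an independent rate-one Poisson clock at each vertex. The vertices of the first $N$ rings are independent and uniform, so they drive $N$ steps of the Glauber dynamics. Censor the rings as follows. For $1\le j\le R$, keep only the rings at centers of $U_{i_j}$ during $[2j-2,2j-1)$, and only the rings at leaves of $U_{i_j}$ during $[2j-1,2j)$. Discard all rings after time $2R$. Started from $I^+$, the censored updates produce the law $\nu^+$.

The number of rings before time $2R$ is Poisson with mean at most $N/2$. It exceeds $N$ with probability at most $\e^{-N/6}$. Outside this event, the censored sequence is a subsequence of the first $N$ updates.

Let $\operatorname{ht}(I):=|I\cap I^+|-|I\cap I^-|$. This function is increasing, and its range has length $n$. Let $I_N^\pm$ be the state of the Glauber dynamics after $N$ steps from $I^\pm$. Applying Proposition~\ref{prop:censor} conditionally on the clocks gives
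\[
\E[\operatorname{ht}(I_N^+)]\le\E_\mu[\operatorname{ht}]+n\bigl(\zeta+\e^{-N/6}\bigr).
\]
The same argument, with its own sequence of indices, gives $\E[\operatorname{ht}(I_N^-)]\ge\E_\mu[\operatorname{ht}]-n(\zeta+\e^{-N/6})$.

Under the monotone coupling, every trajectory lies between these two. If $I_N^+\ne I_N^-$, their heights differ by at least $1$. Hence
\[
d_{\mathrm{TV}}(N)\le\E[\operatorname{ht}(I_N^+)-\operatorname{ht}(I_N^-)]\le2n\bigl(\zeta+\e^{-N/6}\bigr).
\]
This is less than $1/4$ for some $N=O(\gamma^{-1}n\log n)$. Taking $N$th roots and letting $N\to\infty$ shows that the spectral gap is $\Omega(\gamma/n)$.
\end{proof}

\subsection{Entropy contraction on stars (proof of Lemma~\ref{lem:star})}

The kernel $K_i$ does not change $X_{V\setminus U_i}$. Given these spins, $\mu$ is a product of hardcore models on stars, with some fugacities set to zero, and $K_i$ is a product of kernels on these stars. By the chain rule and Proposition~\ref{prop:tensor}, it suffices to prove contraction by a factor $1-1/100$ on a single star.

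Let the star have center $u$ and set of leaves $L$. Let $P_u$ be the update at $u$, and let $K_L$ update each leaf independently with probability $q$. Our kernel is $(1-q)K_L+qP_uK_L$.

Put $\nu'=\nu P_u$. We claim that
\begin{equation}\label{eq:star}
D_{\nu'}(\{u\})\le\lambda_u\,D_{\nu'}(L\mid\{u\}).
\end{equation}
This is trivial if $\lambda_u=0$. Otherwise, the density $f=\nu'/\mu$ takes the same value $\alpha$ on the two independent sets $\{u\}$ and $\varnothing$. Let $\beta=\E_\mu[f\mid X_u=0]$. Then $\beta>0$ and $\mu_u\alpha+(1-\mu_u)\beta=1$, so
\[
D_{\nu'}(\{u\})=\mu_u\alpha\log\alpha+(1-\mu_u)\beta\log\beta=\mu_u\Phi(\alpha,\beta)-(\beta-1-\log\beta)\le\mu_u\Phi(\alpha,\beta).
\]
On the other hand,
\[
D_{\nu'}(L\mid\{u\})=\sum_{I\not\ni u}\mu(I)\,\Phi(f(I),\beta)\ge\mu(\varnothing)\,\Phi(\alpha,\beta).
\]
Since $\mu_u=\lambda_u\mu(\varnothing)$, the claim follows.

By \eqref{eq:star}, $D_{\nu'}(L\mid\{u\})\ge\KL{\nu'}\mu/30$. Given $X_u$, the leaves are independent under $\mu$. Updating one leaf with probability $q$ contracts its relative entropy by $1-q$, by convexity. Proposition~\ref{prop:tensor} therefore gives
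\[
\KL{\nu'K_L}\mu\le\KL{\nu'}\mu-q\,D_{\nu'}(L\mid\{u\})\le(1-q/30)\,\KL\nu\mu .
\]
Also $\KL{\nu K_L}\mu\le\KL\nu\mu$. By convexity, the full kernel contracts by $1-q^2/30\le1-1/100$. \qed

\subsection{Factorization over stars (proof of Lemma~\ref{lem:factor})}

We first state two ingredients. One is a degree-free form of entropic independence, and the other is the factorization at small fugacity.

\begin{lemma}\label{lem:EI}
Under Condition~\ref{cond:sub} with $\delta>0$, every $\nu$ satisfies
\[
\sum_v\Phi(\nu_v,\mu_v)\le O(\delta^{-2})\,\KL\nu\mu .
\]
\end{lemma}

\begin{lemma}\label{lem:small}
If all fugacities are at most $1/60$, then every $\nu$ satisfies
\[
\KL\nu\mu\le7\sum_{i=0}^2D_\nu(U_i\mid V\setminus U_i).
\]
\end{lemma}

We combine them by the localization argument of~\cite{CFYZ21,CE22}, which we include for completeness.

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
By continuity, assume that $f=\nu/\mu$ is positive on the support of $\mu$. Give each vertex an independent exponential clock of mean one. Let $Y_s$ be the set of occupied vertices whose clock has rung by time $s$. Let $\pi_s$ and $\pi_s'$ be the laws of $Y_s$ under $\mu$ and $\nu$. Given $Y_s=S$, let $\mu^{S}$ and $\nu^{S}$ be the corresponding laws of the set of remaining occupied vertices. These two laws also depend on $s$.

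The law $\mu^S$ is the hardcore model with fugacity zero on $S$ and its neighbors, and fugacity $\e^{-s}\lambda_v$ elsewhere. It satisfies Condition~\ref{cond:sub} with parameter $\delta_s=1-(1-\delta)\e^{-s}$. Define
\[
h(s):=\Ent(f\mid Y_s)=\KL\nu\mu-\KL{\pi_s'}{\pi_s}=\sum_S\pi_s'(S)\,\KL{\nu^S}{\mu^S}.
\]

The process $Y_s$ jumps from $S$ to $S\cup\{v\}$ at rate $\mu_v^S$ under $\mu$, and at rate $\nu_v^S$ under $\nu$. For $s>0$ and $v\notin S$, we have $\pi_s(S\cup\{v\})=(\e^s-1)\,\pi_s(S)\,\mu_v^S$, and likewise for $\pi'_s$. Hence $f_s:=\pi_s'/\pi_s$ satisfies $f_s(S\cup\{v\})=f_s(S)\,\nu_v^S/\mu_v^S$ whenever $\mu_v^S>0$. Summing over the possible jumps,
\begin{align*}
-h'(s)&=\sum_{S,v}\Bigl[\pi_s'(S)\,\nu_v^S\log\frac{f_s(S\cup\{v\})}{f_s(S)}-\pi_s(S)\,\mu_v^S\bigl(f_s(S\cup\{v\})-f_s(S)\bigr)\Bigr]\\
&=\sum_S\pi_s'(S)\sum_v\Phi(\nu_v^S,\mu_v^S)\ \le\ O(\delta_s^{-2})\,h(s),
\end{align*}
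where the last step is Lemma~\ref{lem:EI}. For $s\le8$ we have $\delta_s\ge\max\{\delta,s/9\}$, so $\int_0^8\delta_s^{-2}\,\mathrm ds\le18/\delta$. Therefore
\[
\KL\nu\mu=h(0)\le\e^{O(1/\delta)}\,h(8).
\]
At time $8$, all fugacities of $\mu^S$ are at most $29\e^{-8}<1/60$. Apply Lemma~\ref{lem:small} to each pair $(\nu^S,\mu^S)$ and average over $S\sim\pi_8'$. This gives
\[
h(8)\le7\sum_{i}\Ent(f\mid Y_8,X_{V\setminus U_i})\le7\sum_i\Ent(f\mid X_{V\setminus U_i})=7\sum_iD_\nu(U_i\mid V\setminus U_i).\qedhere
\]
\end{proof}

\subsubsection{Entropic independence (proof of Lemma~\ref{lem:EI})}

Delete the vertices of fugacity zero, and put $m_v:=(1-\nu_{p_v})\,a_v\le a_v$. Apply the chain rule from the roots downward, and then \eqref{eq:more-cond}. For a root, the conditioning on its parent is empty. We obtain
\begin{equation}\label{eq:chain}
\KL\nu\mu\ge\sum_vD_\nu(\{v\}\mid\{p_v\})\ge\sum_v\Phi(\nu_v,m_v).
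\end{equation}
The second inequality keeps only the term with $X_{p_v}=0$ and $X_v=1$.

Define vectors by $z_v=\nu_v-\mu_v$ and $y_v=\nu_v-m_v$. By \eqref{eq:recursion}, $y=(\Id+A)z$ and $m_v-\mu_v=-(Az)_v$. Since $A$ commutes with $(\Id+A)^{-1}$, we have $\norm{Az}\le\Gamma\norm{Ay}$. Using \eqref{eq:budget}, \eqref{eq:subgauss}, and \eqref{eq:chain} in turn,
\[
\norm{Ay}^2=\sum_uy_u^2\sum_{v\in C(u)}a_v\le\sum_uy_u^2\log\frac{29}{a_u}\le11\sum_u\Phi(\nu_u,m_u)\le11\,\KL\nu\mu .
\]
Finally, \eqref{eq:triangle} and $\mu_v\ge a_v/30$ give
\[
\sum_v\Phi(\nu_v,\mu_v)\le2\sum_v\Phi(\nu_v,m_v)+30\norm{Az}^2\le(2+330\,\Gamma^2)\,\KL\nu\mu .
\]
The lemma follows from \eqref{eq:Gamma-bound}. \qed

\subsubsection{Factorization at small fugacity (proof of Lemma~\ref{lem:small})}

The following inequality says that a root and its grandchildren are weakly dependent, whatever the degrees.

\begin{lemma}\label{lem:hyper}
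On a rooted tree with all fugacities at most $1/60$, every $\nu$ satisfies
\[
4D_\nu(L_0)+7D_\nu(L_2)\le8D_\nu(L_0\cup L_1\cup L_2).
\]
\end{lemma}

\begin{proof}
Let $u$ be the root, $a=a_u$, and $Z=X_{L_2}$. Put $m:=\E_\mu[X_u\mid Z]$. Norms in this proof are $L^p(\mu)$ norms.

Call a child $w$ of $u$ \emph{open} if none of its children is occupied. Then
\[
m\le\frac m{1-m}=\lambda_u\prod_{w\text{ open}}(1+\lambda_w)^{-1}.
\]
Given the spins on $L_0\cup L_1$, the children are open independently. The child $w$ is open with probability at least $\omega_w:=\prod_{v\in C(w)}(1-a_v)$. By \eqref{eq:recursion}, $\lambda_w\omega_w=a_w/(1-a_w)$. Also $1-(1+\lambda_w)^{-8}\ge8\lambda_w/(1+8\lambda_w)\ge4\lambda_w$. Hence
\[
\E_\mu[m^8]\le\lambda_u^8\prod_w(1-4\lambda_w\omega_w)\le\lambda_u^8\prod_w(1-a_w)^4=\lambda_u^4\Bigl(\frac a{1-a}\Bigr)^4,
\]
where the second step uses $\e^{-a_w/(1-a_w)}\le1-a_w$. Since $\norm{m-a}_8\le2\norm m_8$ and $56/60<(60/61)^2\le(1-a)^2$, we get
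\begin{equation}\label{eq:moment}
14\norm{m-a}_8^2\le56\lambda_u\frac a{1-a}\le a(1-a).
\end{equation}

For any mean-zero random variable $N$ and any real $c$,
\begin{equation}\label{eq:smooth}
\norm{c+N}_8^2\le c^2+14\norm N_8^2 .
\end{equation}
To see this, scale so that $c=1$ (the case $c=0$ is trivial), and put $y=\norm N_8$. Using $2y^{2j+1}\le y^{2j}+y^{2j+2}$,
\[
\E(1+N)^8\le1+\sum_{j=2}^8\binom8jy^j\le1+56y^2+126y^4+60y^6+5y^8\le(1+14y^2)^4 .
\]

Every function of $X_u$ has the form $F=c+c'(X_u-a)$, and then $\E_\mu[F\mid Z]=c+c'(m-a)$. So \eqref{eq:moment} and \eqref{eq:smooth} give $\norm{\E_\mu[F\mid Z]}_8\le\norm F_2$. By H\"older's inequality, $\E_\mu[FG]\le\norm F_2\norm G_{8/7}$ for every function $G$ of $Z$.

Let $f=\nu/\mu$, and take $F=\E_\mu[f\mid X_u]^{1/2}$ and $G=\E_\mu[f\mid Z]^{7/8}$. Then $\E_\mu[FG]\le1$. The variational formula for relative entropy yields
\[
D_\nu(L_0\cup L_1\cup L_2)\ge\E_\nu[\log(FG)]=\tfrac12D_\nu(L_0)+\tfrac78D_\nu(L_2).\qedhere
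\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Write $L_{<k}$ for the union of the levels of depth less than $k$, and define
\[
e_k:=D_\nu(L_k\mid L_{<k}),\qquad b_k:=D_\nu(L_k\cup L_{k+1}\mid L_{<k}\cup L_{k+2}).
\]
By the chain rule, $\sum_ke_k=\KL\nu\mu$ and $e_k+e_{k+1}+e_{k+2}=D_\nu(L_{k+2}\mid L_{<k})+b_k$.

Given the spins on $L_{<k}$, the subtrees rooted in $L_k$ carry independent hardcore models with fugacities at most $1/60$. Apply Lemma~\ref{lem:hyper} to the top three levels of each, and tensorize by Proposition~\ref{prop:tensor}. This gives
\[
4e_k+7D_\nu(L_{k+2}\mid L_{<k})\le8(e_k+e_{k+1}+e_{k+2}),
\]
that is, $4e_k\le7b_k+e_k+e_{k+1}+e_{k+2}$. Summing over $k\ge0$, we obtain $\KL\nu\mu\le7\sum_kb_k$.

Finally, the chain rule, the Markov property of $\mu$, and \eqref{eq:more-cond} give
\[
D_\nu(U_i\mid V\setminus U_i)=\sum_{k\equiv i}D_\nu\bigl(L_k\cup L_{k+1}\bigm|(V\setminus U_i)\cup L_{<k}\bigr)\ge\sum_{k\equiv i}b_k .
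\]
Summing over $i$ completes the proof.
\end{proof}

\subsection{Non-reconstruction (proof of Corollary~\ref{cor:recon})}\label{sec:recon}

The passage from a spectral gap to non-reconstruction is due to~\cite{BKMP05}. With Lemma~\ref{lem:factor} it is short, so we give it directly.

Let $\lambda=(1-\delta)\lks(\min\{d,5\})$ with $\delta\in(0,1)$, and let $x=x_d(\lambda)$. Consider the complete $d$-ary tree of depth $\ell$ with root $r$. Give the internal vertices fugacity $\lambda$, and give the leaves fugacity $x/(1-x)=\lambda(1-x)^d\le\lambda$. By \eqref{eq:recursion}, $a_v=x$ for every $v$. So this hardcore model $\mu$ is the broadcast process up to depth $\ell$, and it satisfies Condition~\ref{cond:sub}.

Apply Lemma~\ref{lem:factor} to densities $1+sF$ with $\E_\mu F=0$, and let $s\to0$. This gives
\[
\gamma\,\Var_\mu(F)\le\frac13\sum_{i=0}^2\E_\mu\bigl[\Var_\mu(F\mid X_{V\setminus U_i})\bigr]
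\]
for some $\gamma=\e^{-O(1/\delta)}\in(0,1)$ independent of $\ell$. The operator $QF:=\frac13\sum_i\E_\mu[F\mid X_{V\setminus U_i}]$ is positive semidefinite. It therefore contracts the $L^2(\mu)$ norm of mean-zero functions by a factor $1-\gamma$.

Suppose that $F$ depends only on the levels up to $j$. In computing $QF$, only the stars with centers at depth at most $j$ need to be resampled. Hence $QF$ depends only on the levels up to $j+2$. If $j+1<\ell$, these stars avoid $L_\ell$, so $\E_\mu[QF\mid X_{L_\ell}]=\E_\mu[F\mid X_{L_\ell}]$. Starting from $F=X_r-x$ and iterating $\lfloor\ell/2\rfloor$ times, we get
\[
\Var_\mu\bigl(\E_\mu[X_r\mid X_{L_\ell}]\bigr)\le\E_\mu\bigl[(Q^{\lfloor\ell/2\rfloor}F)^2\bigr]\le(1-\gamma)^{2\lfloor\ell/2\rfloor}.
\]
This tends to zero, which proves non-reconstruction. The remaining statements follow from the Kesten--Stigum theorem and from $\lks(5)=\min_{2\le d\le5}\lks(d)$. \qed

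\end{document}
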